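\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newcommand{\real}{\mathbb{R}}
\newcommand{\tran}{\mathsf{T}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mse}{\mathrm{MSE}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\dnorm}{\mathcal{N}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\si}{\mathsf{I}}
\newcommand{\sv}{\mathsf{V}}
\newcommand{\giv}{\mid}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title{Optimizing tie-breaker designs with many features}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A program that awards a treatment by a fitted score must balance its
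gain on present subjects against the quality of its future scores.
Tie-breaker designs do this by randomizing near the cutoff. We find the
best possible balance, over all sequential designs, when the number of
features in the score is proportional to the number of subjects. The
features are independent, the outcomes follow generalized linear
models, and the coefficients have an arbitrary IID prior with four
moments. We give a formula for the limiting information in any design.
It extends the replica formula from independent to adaptively collected
data, and it depends on the whole history of the allocation. It reduces
the exploration-exploitation problem to a deterministic control problem
whose solutions are index rules. In linear regression, the accuracy of
the refitted score depends only on how many subjects were treated. A
regression discontinuity design then learns as much as a randomized
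trial, and one with a moving cutoff is optimal. For binary outcomes it
matters who is treated, and a wider tie-breaker window can help or
hurt. Even so, in two-arm probit and logistic models the optimal
limiting rule does not randomize.
\end{abstract}

\section{Introduction}

A retailer chooses which customers get a discount. A hospital chooses
which patients get a care manager, and a foundation chooses which
applicants get a grant. These choices are often made from a score that
was fit to hundreds of features of earlier subjects and will be refit
as new outcomes come in. Every assignment then does two jobs. It
produces some gain for the present subject, and it produces a data
point that shapes the score for later ones.

Treating exactly those whose score exceeds a cutoff is a regression
discontinuity design (RDD). Assigning by coin toss is a randomized
controlled trial (RCT). A tie-breaker design tosses the coin only for
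the fraction $\Delta$ of subjects nearest the cutoff. \citet{ov} worked
out the tradeoff for a fixed score and two regression lines. Efficiency
rises with $\Delta$, gain falls, and the best $\Delta$ depends on a
price for information that the user must supply. They ended with the
case of a score fit to many variables. They anticipated that
randomizing would improve the data for refitting it, and left the
question open.

In this paper we answer that question, and solve the design problem
behind it, in the limit where the number $N$ of subjects is
proportional to the number $d$ of features. We allow every design in
which a treatment depends on the subject's features and on all earlier
data. Our main contribution is an exact description of what such
designs can gain and learn. It covers the case where information has no
outside price and is worth only what it earns on later subjects.

Work on tie-breakers has kept the dimension fixed. \citet{li}
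characterize optimal designs for the two line model, \citet{kluger}
study kernel regression, and \citet{morrison} choose treatment
probabilities for multiple regression by convex optimization. The
sequential problem is a contextual bandit. For rates of regret with a
long horizon, and conditions under which greedy rules attain them, see
\citet{gz} and \citet{bastani}.

The closest result to ours is by \citet{singhvi}. They find the exact
Bayes regret of a linear bandit with $N$ proportional to $d$, when the
prior, the features and the noise are all Gaussian. There the posterior
covariance is a function of the design matrix, whose limiting spectrum
no policy can change, and so the greedy policy is optimal. With any
other prior or link, the spectrum no longer determines the error. We
will see that learning can then depend on the policy. Their conclusion
about greedy selection is a special case in Section~\ref{sec:linear}.

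For independent observations, the limiting information is given by the
replica formula of statistical physics. It was proved for linear models
by \citet{reeves} and \citet{bmdk}, and for generalized linear models
by \citet{bkmmz}. Adaptive designs fall outside those theorems, because
the features that a treatment receives depend on earlier outcomes.
There are sharp asymptotics for selecting data in one or two stages
\citep{kolossov,cuilu}, and replica calculations for active learning
\citep{csz}. We know of no earlier proof of such a formula for
arbitrary sequential designs.

Our proof borrows several ideas. Adding one observation at a time, with
a conditional central limit theorem, follows \citet{reeves}; see also
\citet{df}. Revealing a little side information to decorrelate the
posterior is from \citet{montanari}, and we use the Gaussian form in
\citet{elalaoui}. Identifying the limit by a Hamilton--Jacobi equation
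follows \citet{mourrat}, and \citet{chenxia} do this for generalized
linear models. The new step is to derive that equation along each
realization of an arbitrary design. Its coefficients are random and are
read off from the allocation that actually took place.

Section~\ref{sec:setup} gives the model. Section~\ref{sec:plans}
introduces a plan, which says at each time how accurate a score is used
and how the treatment depends on it. A finite dimensional minimization
gives the accuracy that a plan earns. We call a plan feasible if it
never uses more accuracy than it has earned. Section~\ref{sec:eff}
shows that in the limit every design follows a feasible plan, possibly
a random one. Section~\ref{sec:cost} shows that every feasible plan can
be carried out, and so obtains the optimal tradeoff.

The later sections describe the optimum. Section~\ref{sec:sliding}
shows that it gives each subject the treatment with the largest index,
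a weighted sum of expected gain and Fisher information.
Section~\ref{sec:linear} takes up linear regression, with any prior.
All designs that treat the same fraction of subjects have the same
limiting error, so a tie-breaker window gives up gain and gets nothing
back. Section~\ref{sec:binary} takes up binary outcomes. There a window
can improve the refitted score, as \citet{ov} anticipated, but it can
also make it worse, and the optimal plan has no window.
Section~\ref{sec:discussion} discusses the use and the limits of these
findings.

We end with some history. \citet{woodroofe} found that a covariate can
make the myopic rule asymptotically optimal in a bandit problem.
\citet{sos} used the nonrigorous replica method to study a perceptron
whose examples were screened using its current posterior, so that its
past accuracy affects its present learning. The first idea reappears
here for linear outcomes. The second is why our general formula has a
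memory.

\section{Setup}\label{sec:setup}

Subjects $i=1,2,\dots$ arrive in order. Subject $i$ has features
$F_i\in\real^d$, gets a treatment $z_i\in\{1,\dots,K\}$, and yields an
outcome $Y_i$. Treatment $a$ has a coefficient vector $\theta_a$, the
$a$'th column of $\Theta\in\real^{d\times K}$. Put
$u_i=\Theta^\tran F_i\in\real^K$. Given $\Theta$, the earlier data,
$F_i$ and $z_i=a$, the outcome has density $p_a(y\giv u_{i,a})>0$ with
respect to a measure that we write as $\mathrm{d}y$. Known intercepts
can be built into $p_a$. When $K=2$ we label the treatments $\pm1$.
Then $\theta_z=\beta+z\gamma$ with additive noise gives the general
regression model of \citet{ov}.

We let $d\to\infty$ and keep everything else fixed. For some
$L<\infty$ we assume the following.
\begin{itemize}
\item[(A1)] The $F_i$ are IID and independent of $\Theta$. Their
entries are independent, with mean $0$, variance $1/d$ and fourth
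moment at most $L/d^2$.
\item[(A2)] The rows of $\Theta$ come in IID blocks distributed as
$\vartheta\in\real^{b\times K}$, which has finite fourth moments and no
nonrandom column. We put $\Sigma=\e(\vartheta^\tran\vartheta)/b$.
\item[(A3)] For all $a$ and all real $u$ and $u'$,
$$
\int p_a(y\giv u)\log\frac{p_a(y\giv u)}{p_a(y\giv u')}\rd y\le L(u-u')^2,
\qquad
\int p_a(y\giv u)\log^2\frac{p_a(y\giv u)}{p_a(y\giv 0)}\rd y\le L(1+u^4).
$$
\item[(A4)] For each $a$ there is a function $T_a$ with $|T_a|\le1$
such that $\int T_a(y)p_a(y\giv u)\rd y$ is strictly increasing in $u$.
\end{itemize}
The reader may take $b=1$. The prior may be sparse or discrete, and the
columns may be dependent or even equal. Conditions (A3) and (A4) hold
for logistic and probit regression, and for linear regression with
Gaussian, Laplace or Student's $t$ errors.

Let $\ch_i$ be the history $(F_j,z_j,Y_j)_{j\le i}$. A \emph{design} is
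any choice of the probabilities $\Pr(z_i=a\giv\ch_{i-1},F_i)$, from
which $z_i$ is drawn using fresh random numbers. It may depend on $d$.
This includes tie-breakers on any running variable, Thompson sampling,
and designs that see outcomes only after a delay.

The refitted coefficients are $\hat\Theta_N=\e(\Theta\giv\ch_N)$, with
error matrix
$$
\mse_N=\frac1d\,\e\bigl((\Theta-\hat\Theta_N)^\tran(\Theta-\hat\Theta_N)\bigr)\in\real^{K\times K}.
$$
This is also the mean squared error in predicting $u$ for a new
subject. Treatment $a$ brings a gain $g_a(u)$, where $g_a$ is
continuous and $|g_a(u)|\le L(1+|u|^2)$. For a price matrix
$A\succeq0$, the best attainable value is
\begin{equation}\label{eq:value}
v_{N,d}=\sup_{\text{designs}}\Bigl\{\frac1d\sum_{i=1}^N\e(g_{z_i}(u_i))-\tr(A\,\mse_N)\Bigr\}.
\end{equation}
Taking $A=0$ gives the Bayes optimal reward in the bandit problem.

We measure time by $t=i/d$. The \emph{record} $\mu_d$ of a design is
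the image of Lebesgue measure on $(0,\infty)$ under
$t\mapsto(t,u_{\lceil td\rceil},z_{\lceil td\rceil})$. It is a random
measure that says who got which treatment and when. Gains and budgets
are integrals against it. Convergence of records means weak convergence
on every bounded interval of time.

\section{Plans and their learning curves}\label{sec:plans}

Our formula combines two small problems, one for the prior and one for
the outcomes. Below, $G$ denotes standard Gaussian noise, independent
of everything else.

For the first problem, let $\cc$ consist of the unit vectors
$e_a\in\real^K$ and their pairwise sums. For $h\in[0,\infty)^\cc$,
suppose that we see $\sqrt{h_c}\,\vartheta c+G_c$ for each $c\in\cc$.
Let $b\,\si(h)$ be the mutual information between $\vartheta$ and these
observations. With $\hat\vartheta$ the posterior mean, let
$\sv(h)=\e((\vartheta-\hat\vartheta)^\tran(\vartheta-\hat\vartheta))/b$.
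The matrix $\sv$ is continuous, has positive diagonal, and is
nonincreasing in $h$ in the semidefinite order. By \citet{gsv},
\begin{equation}\label{eq:immse}
\partial\si/\partial h_c=c^\tran\sv(h)c/2.
\end{equation}
We write $h_a$ for $h_{e_a}$, and regard $r\in[0,\infty)^K$ as an $h$
that vanishes off the unit vectors.

For the second problem, let $u\sim\dnorm(w,m)$ and
$Y\sim p_a(\cdot\giv u)$. Let $\bar p_a(y\giv w,m)$ be the density of
$Y$, let $j_a(w,m)$ be the mutual information between $u$ and $Y$, and
let $\kappa_a(w,m)$ be the Fisher information for $w$ in $Y$. For
$m\le\bar m$ put
$$
j_a(w,\bar m,m)=\e\bigl(j_a(w+\sqrt{\bar m-m}\,G,m)\bigr),\qquad
\kappa_a(w,\bar m,m)=\e\bigl(\kappa_a(w+\sqrt{\bar m-m}\,G,m)\bigr).
$$
These describe a subject who was assigned when the error variance of
the score was $\bar m$, and whose outcome is used after it has fallen
to $m$.

\begin{proposition}\label{prop:one}
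The function $m\mapsto\kappa_a(w,\bar m,m)$ is continuous and
nonincreasing on $(0,\bar m]$, with values in $(0,2L]$, and
$j_a(w,\bar m,m)=\frac12\int_0^m\kappa_a(w,\bar m,x)\rd x$.
\end{proposition}
\begin{proof}
Let $W$ be a Brownian motion started at $w$, and let
$Y\sim p_a(\cdot\giv W_{\bar m})$. Then
$j_a(w,\bar m,m)=I(W_{\bar m};Y\giv W_{\bar m-m})$, which is at most
$Lm$ by (A3). For almost every $y$, the process
$X_q=\bar p_a(y\giv W_q,\bar m-q)$ is a positive martingale. It\^o's
formula for $X\log X$, integrated over $y$, gives the integral formula,
which is de Bruijn's identity. The process
$\dot X_q=\partial_w\bar p_a(y\giv W_q,\bar m-q)$ is also a martingale.
By Jensen's inequality $\e(\dot X_q^2/X_q)$ is nondecreasing in $q$,
which gives the monotonicity and then the bound $2L$. Finally,
$\kappa_a(w,m)=\var(\e(u\giv Y))/m^2$ is at most $1/m$. It is
continuous by dominated convergence, and positive because $u$ and
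$T_a(Y)$ are positively correlated.
\end{proof}

We define $\kappa_a(w,\bar m,0)$ by continuity.

A \emph{plan} is a measurable family $(V_t,\pi_t)_{t\ge0}$, where
$0\preceq V_t\preceq\Sigma$ and $\pi_t(\cdot\giv w)$ is a distribution
on treatments for each $w\in\real^K$. At time $t$ it draws a score, a
treatment and a true index according to
\begin{equation}\label{eq:plan}
w\sim\dnorm(0,\Sigma-V_t),\qquad z\sim\pi_t(\cdot\giv w),\qquad u=w+V_t^{1/2}G.
\end{equation}
Let $\mu_t$ be the law of $(u,z)$. The record of the plan is
$\mathrm{d}t\,\mu_t$. For example, an RCT has $V_t=\Sigma$ and
$\pi_t=1/K$.

For $m\ge0$ and $x\ge0$ define
\begin{align}
J_{t,a}(m)&=\e\bigl(\pi_t(a\giv w)\,j_a(w_a,V_{t,aa},m\wedge V_{t,aa})\bigr),
\qquad \bar J_{t,a}(m)=\int_0^tJ_{s,a}(m)\rd s,\notag\\
\Gamma_{t,a}(x)&=\sup_{m\ge0}\{\bar J_{t,a}(m)-xm/2\}.\label{eq:gamma}
\end{align}
By Proposition~\ref{prop:one}, $J_{t,a}$ is concave, nondecreasing and
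$L$-Lipschitz. It vanishes at $0$ and is constant beyond $\Sigma_{aa}$.
Now let
\begin{equation}\label{eq:psi}
\Psi_t(r;h)=\si(h+r)+\sum_{a=1}^K\Gamma_{t,a}(r_a),\qquad r\in[0,\infty)^K,
\end{equation}
and let $r_t(h)$ be its coordinatewise largest minimizer, which we show
below to exist. The \emph{information} and the \emph{learning curve} of
the plan are
\begin{equation}\label{eq:main}
I^*_t=\min_r\Psi_t(r;0)\qquad\text{and}\qquad V^*_t=\sv(r_t(0)).
\end{equation}
The plan is \emph{feasible} if $V^*_t\preceq V_t$ for almost all $t$.

\begin{proposition}\label{prop:plans}
\begin{itemize}
\item[(a)] The largest minimizer $r_t(h)$ exists. It does not decrease
if $h$ increases, or if a change of plan or of time adds nondecreasing
functions to the $\bar J_{t,a}$. Moreover $r_t(h)\to r_t(0)$ as
$h\to0$, and $V_t^*$ is nonincreasing and right continuous in $t$.
\item[(b)] For a feasible plan,
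\begin{equation}\label{eq:state}
r_{t,a}(0)=\int_0^t\e\bigl(\pi_s(a\giv w)\,\kappa_a(w_a,V_{s,aa},V^*_{t,aa})\bigr)\rd s,
\end{equation}
where $w\sim\dnorm(0,\Sigma-V_s)$ inside the integral.
\item[(c)] For a feasible plan, $I^*$ and $V^*$ are unchanged if each
$J_{s,a}$ is replaced by a concave nondecreasing function that agrees
with it on $[0,V_{s,aa}]$. Two feasible plans with the same record have
the same $I^*$ and $V^*$.
\end{itemize}
\end{proposition}
\begin{proof}
Part (a) uses the lattice argument of \citet{topkis}. Each
$\Gamma_{t,a}$ is continuous and vanishes on $[2Lt,\infty)$, while
$\si$ is strictly increasing in $r_a$. The minimizers therefore form a
nonempty compact subset of $[0,2Lt]^K$. Let $r$ minimize $\Psi$, and
let $\tilde r$ minimize the function $\tilde\Psi$ obtained after the
stated changes. For almost all $x$, the number $-2\Gamma_{t,a}'(x)$ is
the maximizing $m$ in~\eqref{eq:gamma}. The changes cannot decrease it,
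so $\tilde\Gamma_{t,a}-\Gamma_{t,a}$ is nonincreasing. The gradient of
$\si$ is also nonincreasing. Hence
$$
\tilde\Psi(r\vee\tilde r)-\tilde\Psi(\tilde r)\le\Psi(r)-\Psi(r\wedge\tilde r)\le0,
$$
and $r\vee\tilde r$ minimizes $\tilde\Psi$. Taking $\tilde\Psi=\Psi$
shows that there is a largest minimizer, and the general case gives the
monotonicity. As $h\to0$, or as time decreases to $t$, any limit of
largest minimizers is at least $r_t(0)$ and minimizes
$\Psi_t(\cdot\,;0)$. It therefore equals $r_t(0)$.

For (b), let $r=r_t(0)$ and $m=V^*_{t,aa}>0$. Form $\tilde r$ by
replacing $r_a$ with twice the left derivative of $\bar J_{t,a}$ at
$m$. Then $m$ attains $\Gamma_{t,a}(\tilde r_a)$. Because $\si$ is
concave in $r_a$, with slope $m/2$ at $r$,
$$
\si(\tilde r)+\Gamma_{t,a}(\tilde r_a)\le\si(r)+\bar J_{t,a}(m)-r_am/2\le\si(r)+\Gamma_{t,a}(r_a).
$$
Both must be equalities. So $\tilde r$ is a minimizer, giving
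$\tilde r_a\le r_a$, and $m$ attains $\Gamma_{t,a}(r_a)$, giving
$r_a\le\tilde r_a$. Feasibility gives $m\le V_{s,aa}$ for almost all
$s\le t$, and Proposition~\ref{prop:one} then yields~\eqref{eq:state}.

For (c), the replacement can only increase $\Psi_t$. It leaves
$\bar J_{t,a}$ unchanged on $[0,m]$, so $r_a/2$ is still its left
derivative at $m$, and $\Psi_t(r;0)$ is unchanged. The minimum and the
largest minimizer are thus the same. Finally, for $x\le V_{s,aa}$ we
have $J_{s,a}(x)=\int j_a(w,x)\,\nu(\mathrm{d}w)$, where $\nu$ is the
unique measure whose convolution with $\dnorm(0,x)$ is
$\mu_s(u_a\in\cdot\,,z=a)$. For two plans with the same record, the
function $J_{s,a}$ of the one with larger $V_{s,aa}$ is therefore a
valid replacement in both.
\end{proof}

Equation~\eqref{eq:state} explains the formula. At time $t$ the data
are worth a Gaussian observation of each $\theta_a$ with precision
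$r_{t,a}(0)$. That precision is the total Fisher information of the
subjects who got treatment $a$, all reassessed at the present accuracy.
The equation can have several solutions, and~\eqref{eq:main} selects
one. The selected solution can jump, as it does for independent data
with sparse priors \citep{bkmmz}.

\section{Efficiency of a general design}\label{sec:eff}

\begin{theorem}\label{thm:eff}
Take any sequence of designs, one for each $d$. Every subsequence has a
further subsequence along which $\mu_d$ converges in distribution to
the record of a random plan with $V_t=V_t^*$ for almost all $t$. Along
it, the following hold whenever $N/d\to t$.
\begin{itemize}
\item[(i)] $I(\Theta;\ch_N)/d\to\e(I^*_t)$, and
$\liminf\tr(A\,\mse_N)\ge\e(\tr(AV_t^*))$ for all $A\succeq0$.
\item[(ii)] Suppose that $V^*$ is nonrandom and continuous at $t>0$.
Suppose also that $\Pr(z_i=a\giv\ch_{i-1})\ge\eta>0$ for all $a$ and
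all $i/d$ in a fixed neighborhood of $t$. Then
$\hat\Theta_N^\tran\hat\Theta_N/d$ and $\hat\Theta_N^\tran\Theta/d$
converge in $L^1$ to $\Sigma-V_t^*$, and $\mse_N\to V^*_t$.
\end{itemize}
\end{theorem}

The probability in (ii) is averaged over $F_i$. It requires no
randomization, and an RDD that treats a fixed fraction of subjects
satisfies it. If the records converge to that of a given feasible plan,
then by Proposition~\ref{prop:plans}(c) the theorem holds with that
plan's $I^*$ and $V^*$, and no subsequence is needed.

We first solve the equation that will arise in the proof. We write
$\partial_c$ for $\partial/\partial h_c$.

\begin{proposition}\label{prop:hj}
Fix a plan. Let $f(t,h)$ be Lipschitz on
$[0,\infty)\times[0,\infty)^\cc$, and nondecreasing and concave in each
$h_a$. Suppose that $f(0,\cdot)=\si$ and
\begin{equation}\label{eq:hj}
\partial_tf=\sum_{a=1}^KJ_{t,a}(2\partial_af)\quad\text{almost everywhere.}
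\end{equation}
Then $f(t,h)=\min_r\Psi_t(r;h)$.
\end{proposition}
\begin{proof}
Let $t>0$ and $J^\circ_{s,a}(x)=\sup_{m\ge0}\{J_{s,a}(m)-xm/2\}$. For
any bounded measurable $\rho_{s,a}\ge0$ with
$\int_0^t\rho_{s,a}\rd s=r_a$,
\begin{equation}\label{eq:split}
\int_0^tJ^\circ_{s,a}(\rho_{s,a})\rd s\ge\Gamma_{t,a}(r_a).
\end{equation}
Equality is attainable. Indeed, if $m$ attains $\Gamma_{t,a}(r_a)$,
then $r_a/2$ is a supergradient of $\bar J_{t,a}$ at $m$, and so it is
an integral of supergradients $\rho_{s,a}/2$ of $J_{s,a}$ at $m$.

Let $f^\epsilon$ be the average of $f(s,h+y)$ over a smooth density for
$y$ on $[0,\epsilon]^\cc$. Along the path
$h(s)=h+\int_s^t\rho_{s'}\rd s'$,
\begin{equation}\label{eq:path}
f^\epsilon(t,h)=f^\epsilon(0,h(0))+\int_0^t\Bigl(\partial_sf^\epsilon-\sum_a\rho_{s,a}\partial_af^\epsilon\Bigr)(s,h(s))\rd s.
\end{equation}
By~\eqref{eq:hj}, the integrand is at most
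$\sum_aJ^\circ_{s,a}(\rho_{s,a})$, since that bound holds for $f$ and
is preserved by averaging. Taking equality in~\eqref{eq:split} and
letting $\epsilon\to0$ gives $f(t,h)\le\Psi_t(r;h)$ for every $r$.

For the reverse, let $\tilde J_{s,a}(m)$ be the average of
$J_{s,a}(m+y)$ over a smooth density on $[0,\delta]$. It is smooth and
concave, and lies between $J_{s,a}$ and $J_{s,a}+L\delta$. Choose the
path by the feedback rule
$$
\rho_{s,a}=2\tilde J_{s,a}'\bigl(2\partial_af^\epsilon(s,h(s))\bigr).
$$
This vector field is nonnegative, bounded and Lipschitz in $h$. Its
divergence is $4\sum_a\tilde J''_{s,a}\,\partial_a^2f^\epsilon\ge0$.
The map $h\mapsto h(s)$ is therefore injective with Jacobian at least
$1$. Let
$\mathrm{err}=|\partial_sf^\epsilon-\sum_aJ_{s,a}(2\partial_af^\epsilon)|$,
which tends to zero in $L^1$ on bounded sets as $\epsilon\to0$. By the
choice of $\rho$, the integrand in~\eqref{eq:path} is at least
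$\sum_aJ^\circ_{s,a}(\rho_{s,a})-KL\delta-\mathrm{err}$.
With~\eqref{eq:split} this gives
$$
f^\epsilon(t,h)\ge\min_r\Psi_t(r;h)-KL\delta t-\int_0^t\mathrm{err}(s,h(s))\rd s.
$$
Integrate over $h$ in any cube. The Jacobian bound makes the last term
vanish as $\epsilon\to0$. Now let $\delta\to0$ and use continuity in
$h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
We give side information to an observer, but not to the design. For
$c\in\cc$ let $\xi_c(x)=x\,\Theta c+B_c(x)$, where the $B_c$ are
independent Brownian motions in $\real^d$. For given $(t,h)$ put
$i=\lceil td\rceil$. Let $\cg$ be generated by $\ch_{i-1}$ and the
paths $\xi_c$ on $[0,h_c]$, and put
$$
M=\e(\Theta\giv\cg),\qquad R_d=(\Theta-M)^\tran(\Theta-M)/d,\qquad w=M^\tran F_i.
$$
Given $\ch_{i-1}$, the pair $(F_i,z_i)$ is independent of
$(\Theta,\xi)$. The entries of $\Theta$, $M$, $u_i$ and $w$ have
uniformly bounded fourth moments, and those of $R_d$ have uniformly
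bounded second moments. We write $X\approx X'$ if
$\int\e|X-X'|\rd t\rd h\to0$ over every bounded box.

\medskip\noindent
\emph{Step 1: the posterior decorrelates.}
Let $S_a$ be the covariance matrix of $\theta_a$ given $\cg$. As a
function of $h_a$, the vector $Me_a$ is a square integrable martingale.
The filtering equation says that its differential is $S_a$ times that
of a standard Brownian motion. Hence
$\int_0^\infty\e\,\tr(S_a^2)\rd h_a\le d\,\Sigma_{aa}$, and
$\tr(S_a^2)/d^2\approx0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:orth}
D^\tran(\Theta-M)/d\approx0
\end{equation}
for any $D\in\real^d$ that is independent of $\Theta$ given $\cg$ and
has $\e|D|^2=O(d)$ uniformly in $(t,h)$. Since
$\Theta^\tran\Theta/d\approx\Sigma$, we get
\begin{equation}\label{eq:overlap}
M^\tran M/d\approx M^\tran\Theta/d\approx\Sigma-R_d.
\end{equation}
In particular $R_d\approx\e(R_d\giv\cg)$. For $h'\ge0$,
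applying~\eqref{eq:orth} at $h+h'$ gives
\begin{equation}\label{eq:mono}
R_d(t,h)-R_d(t,h+h')\approx D^\tran D/d\succeq0,\qquad D=M(t,h+h')-M(t,h).
\end{equation}

\medskip\noindent
\emph{Step 2: the error in the score is Gaussian, whatever the design does.}
Write $\chi(x)=\exp(\sqrt{-1}\,x)$, and let $F$ and $F'$ be new
independent feature vectors. For fixed $x\in\real^d$, Lindeberg's
replacement argument gives
\begin{equation}\label{eq:lind}
\bigl|\e(\chi(x^\tran F))-e^{-|x|^2/(2d)}\bigr|\le Cd^{-3/2}\sum_j|x_j|^3.
\end{equation}
Fix $\omega\in\real^K$. Let $U=(\Theta-M)\omega$, and let $U'$ be an
independent copy of it given $\cg$. Put
$\sigma^2=\e(|U|^2/d\giv\cg)$ and $\phi(x)=\e(\chi(U^\tran x)\giv\cg)$.
By Step~1, $|U|^2/d=\omega^\tran R_d\,\omega\approx\sigma^2$ and
$U^\tran U'/d\approx0$. By~\eqref{eq:lind},
$$
\e\bigl(|\phi(F)-e^{-\sigma^2/2}|^2\giv\cg\bigr)\approx
\e\bigl(e^{-|U-U'|^2/(2d)}-2e^{-\sigma^2/2}e^{-|U|^2/(2d)}+e^{-\sigma^2}\giv\cg\bigr)\approx0.
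$$
The same calculation gives $\phi(F-F')\approx e^{-\sigma^2}$.
Conditioning on $z_i$ as well as $(\cg,F_i)$ does not change the law of
$u_i$. So that law is close to $\dnorm(w,R_d)$, in the sense that their
bounded Lipschitz distance is $\approx0$.

We also need this for the realized subjects. We claim that for each
$a$,
\begin{equation}\label{eq:real}
\int_0^t1\{z_i=a\}\bigl(\chi(\omega^\tran u_i)-\chi(\omega^\tran w)e^{-\omega^\tran R_d\,\omega/2}\bigr)\rd s\approx0,
\end{equation}
with the integrand evaluated at $(s,h)$. Subtracting from each
subject's term its expectation given $(\Theta,\cg)$ leaves bounded
martingale differences, whose contribution is $O(d^{-1/2})$. That
expectation is $\approx X$, where
$$
X=\e\bigl(\psi(F)\{\chi(U^\tran F)-e^{-\sigma^2/2}\}\giv\Theta,\cg\bigr),\qquad
\psi(x)=\Pr(z_i=a\giv\ch_{i-1},F_i=x)\,\chi(\omega^\tran M^\tran x).
$$
The function $\psi$ is $\cg$-measurable and $|\psi|\le1$. Therefore
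$$
\e(|X|^2\giv\cg)\le\e\Bigl(\bigl|\phi(F-F')-e^{-\sigma^2/2}\{\phi(F)+\overline{\phi(F')}\}+e^{-\sigma^2}\bigr|\Bigm|\cg\Bigr)\approx0,
$$
which proves~\eqref{eq:real}.

\medskip\noindent
\emph{Step 3: two expressions for the information.}
Let $f_d(t,h)$ be $1/d$ times the logarithm of the density of the
posterior given $\cg$ with respect to the prior, evaluated at the true
$\Theta$. Its mean is $I(\Theta;\cg)/d$. It\^o's formula gives the
pathwise form of the identity of \citet{duncan}: as $h_c$ varies,
\begin{equation}\label{eq:duncan}
\mathrm{d}f_d=\tfrac12c^\tran R_dc\rd h_c+d^{-1}((\Theta-M)c)^\tran\mathrm{d}B_c.
\end{equation}
Over a bounded interval, the last term contributes variance $O(1/d)$.
With no subjects, $f_d$ is an average over independent blocks, and it
converges to $\si(h)$.

For a law $P$ on $\real$, let $k_a(P)$ be the Kullback--Leibler
divergence of the mixture $\int p_a(\cdot\giv u)P(\mathrm{d}u)$ from
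$p_a(\cdot\giv0)$. Write $k_a(w,m)$ when $P=\dnorm(w,m)$. If $\ell$ is
the likelihood ratio of that mixture, then (A3) and Jensen's inequality
for $x\log_+^2x$ give
\begin{equation}\label{eq:ui}
\int\ell\log^2(\ell)\,p_a(y\giv0)\rd y\le1+L\int(1+u^4)P(\mathrm{d}u).
\end{equation}
Also $p_a(\cdot\giv u)$ is Lipschitz in $u$ in total variation, by
Pinsker's inequality. It follows that $k_a$ is uniformly continuous,
for the bounded Lipschitz distance, on any set of laws with bounded
fourth moments. Moreover $0\le k_a(P)\le L\int u^2P(\mathrm{d}u)$.

The design's probabilities cancel from Bayes' rule. So subject $i$,
with $z_i=a$, increases $d\times f_d$ by
$$
\log\frac{p_a(Y_i\giv u_{i,a})}{p_a(Y_i\giv0)}-\log\frac{\bar p(Y_i)}{p_a(Y_i\giv0)},
$$
where $\bar p$ is the density of $Y_i$ given $(\cg,F_i,z_i)$. Both
terms have bounded second moments by~\eqref{eq:ui}. Given
$(\Theta,\cg,F_i,z_i)$, the first has mean $k_a(u_{i,a},0)$. Given
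$(\cg,F_i,z_i)$, the second has mean $k_a(P)$, where $P$ is the
conditional law of $u_{i,a}$. By Step~2,
$k_a(P)\approx k_a(w_a,R_{d,aa})$. The martingale law of large numbers,
applied to each term in its own filtration, now gives
\begin{equation}\label{eq:time}
f_d(t,h)\approx\si(h)+\int_0^t\sum_a1\{z_i=a\}\bigl(k_a(u_{i,a},0)-k_a(w_a,R_{d,aa})\bigr)\rd s.
\end{equation}

\medskip\noindent
\emph{Step 4: the limit is a plan.}
Shift one coordinate of $(t,h)$ upward by $\delta$. The resulting
change $D$ in $M$ is a martingale increment, so $\e\,\tr(D^\tran D)/d$
is the decrease in $\e\,\tr(R_d)$. That function is bounded and
monotone, so its decrease integrates to $O(\delta)$ over a box. The
expected $L^1$ norm of the change in $R_d$ is thus $O(\delta^{1/2})$,
uniformly in $d$. Approximating $R_d$ by its averages over small cubes
shows that it is tight in $L^1$ on every box.

Let $\nu_d$ be the image of Lebesgue measure under
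$(t,h)\mapsto(t,h,w,z_i)$. The random measures $\mu_d$ and $\nu_d$ are
tight by the moment bounds. Along a subsequence, $(R_d,\mu_d,\nu_d)$
converges in distribution to some
$(R,\ \mathrm{d}t\,\mu_t,\ \mathrm{d}t\,\mathrm{d}h\,\nu_{t,h})$. By
Skorokhod's theorem we may take the convergence to be almost sure. The
$(t,h)$ marginal of $\nu_d$ is Lebesgue measure and $R_d$ converges in
$L^1$. Hence integrals over boxes of bounded continuous functions of
$(t,h,w,z,R_d)$ converge. By the moment bounds, this extends in
probability to functions growing like $|w|^2+\|R_d\|$. We can now pass
to the limit in \eqref{eq:overlap}, \eqref{eq:mono}
and~\eqref{eq:real}, using countably many test functions. Almost
surely, for almost all $(t,h)$,
\begin{itemize}
\item $0\preceq R\preceq\Sigma$, and $R$ is nonincreasing in $h$;
\item $\mu_t$ is obtained from $\nu_{t,h}$ by adding independent
$\dnorm(0,R(t,h))$ noise to $w$;
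\item $u\sim\dnorm(0,\Sigma)$ under $\mu_t$, by~\eqref{eq:lind} and the
law of large numbers.
\end{itemize}

Let $V_t$ be the essential limit of $R(t,h)$ as $h\to0$, which exists
by monotonicity. The Fourier transform of $\nu_{t,h}(\cdot\,,z=a)$ is
that of $\mu_t(\cdot\,,z=a)$ times $\exp(\omega^\tran R(t,h)\omega/2)$.
By L\'evy's continuity theorem, $\nu_{t,h}$ converges as $h\to0$ to a
law $\nu_t$ under which $w\sim\dnorm(0,\Sigma-V_t)$. Let $\pi_t$ be the
conditional law of $z$ given $w$ under $\nu_t$. Then $(V_t,\pi_t)$ is a
plan with record $\mathrm{d}t\,\mu_t$. Also $\nu_{t,h}$ is obtained
from $\nu_t$ by adding $\dnorm(0,V_t-R(t,h))$ noise to $w$.

\medskip\noindent
\emph{Step 5: the plan determines the error.}
Since $j_a(w,m)=\e(k_a(w+\sqrt m\,G,0))-k_a(w,m)$, the right side
of~\eqref{eq:time} converges against test functions to
$$
f(t,h)=\si(h)+\int_0^t\sum_aJ_{s,a}(R_{aa}(s,h))\rd s.
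$$
By~\eqref{eq:duncan}, $\partial_cf=c^\tran Rc/2$ in the sense of
distributions. All first derivatives of $f$ are bounded, so it has a
Lipschitz version, and this version satisfies the hypotheses of
Proposition~\ref{prop:hj}. Thus $f(t,h)=\min_r\Psi_t(r;h)$.

The smooth function $\Psi_t(r_t(h);\cdot)$ touches $f(t,\cdot)$ from
above at $h$, so their derivatives agree wherever those of $f$ exist.
A symmetric matrix is determined by its quadratic form on $\cc$.
By~\eqref{eq:immse}, $R(t,h)=\sv(h+r_t(h))$ almost everywhere. Letting
$h\to0$ and using Proposition~\ref{prop:plans}(a) gives $V_t=V_t^*$.

The functions $\e(f_d)$ are uniformly Lipschitz up to an error
$O(1/d)$, and their integrals over boxes converge to those of $\e(f)$.
So they converge pointwise, and $h=0$ gives the first claim in (i). For
$s>t$ and large $d$ we have $\mse_N\succeq\e(R_d(s,h))$. Average over
$s\in[t+\delta,t+2\delta]$ and $h\in[0,\epsilon]^\cc$. Let
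$d\to\infty$, then $\epsilon\to0$, then $\delta\to0$. Right continuity
of $V^*$ gives the second claim.

\medskip\noindent
\emph{Step 6: removing the side information.}
Assume the hypotheses of (ii). Draw $s$ uniformly from the given
neighborhood of $t$, draw $h$ uniformly from $[0,\epsilon]^\cc$, and
evaluate everything at $(s,h)$. Call a quantity negligible if it tends
to $0$ in probability as $d\to\infty$ and then $\epsilon\to0$. By
Step~5, $R_d-V_s^*$ is negligible.

By the chain rule, for any $n$,
$$
\sum_{i\le n}I(Y_i;\xi(h)\giv\ch_{i-1},F_i,z_i)\le I(\Theta;\xi(h))=d\,\si(h).
$$
Pinsker's inequality then shows that the means of $T_{z_i}(Y_i)$ given
$(\cg,F_i,z_i)$ and given $(\ch_{i-1},F_i,z_i)$ differ negligibly. Let
$\bar T_a(w,m)=\int T_a(y)\bar p_a(y\giv w,m)\rd y$, which is
continuous and strictly increasing in $w$. On the event $z_i=a$, Step~2
shows that the first of those means differs negligibly from
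$\bar T_a(F_i^\tran Me_a,V^*_{s,aa})$.

Let $M'$ be a copy of $M$, independent of $(M,F_i,z_i)$ given
$\ch_{i-1}$. The same statements hold for $M'$, and the second mean
involves neither $M$ nor $M'$. Put $D=(M-M')e_a$. Strict monotonicity
of $\bar T_a$ and tightness of the scores make $1\{z_i=a\}F_i^\tran D$
negligible. On the other hand, with $\ell=|D|/\sqrt d$, the
Berry--Esseen theorem gives
$$
\Pr\bigl(z_i=a,\ |F_i^\tran D|>\delta\giv\ch_{i-1},D\bigr)\ge\eta-\frac\delta\ell-\frac{C\sum_j|D_j|^3}{\ell^3d^{3/2}}
$$
for every $\delta>0$. So $\ell$ is negligible. By the fourth moment
bound, $\e(\ell^2)=2\e|(M-\hat\Theta_{i-1})e_a|^2/d$ also tends to
zero. Together with~\eqref{eq:overlap}, this proves (ii) on average
over $s$. To get it at $t$, note that $\tr(\mse_n)$ is monotone in $n$,
that its increments are
$\e\,\tr((\hat\Theta_n-\hat\Theta_{n'})^\tran(\hat\Theta_n-\hat\Theta_{n'}))/d$,
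and that $V^*$ is continuous at $t$.
\end{proof}

\section{Cost of experimentation}\label{sec:cost}

Theorem~\ref{thm:eff} limits what a design can do. Now we show that
there are no other limits. The difficulty is that the learning curve
can jump, so a design that falls slightly behind its plan might never
catch up. A short pilot keeps it ahead.

\begin{proposition}\label{prop:attain}
Given a feasible plan and $\alpha,\epsilon>0$, one can insert finitely
many periods of RCT, of total length $\epsilon$, into $[0,\alpha]$ with
the following result. There are designs whose records converge in
probability on $[0,\alpha+\epsilon]$ to that of the padded plan. They
refit the score a bounded number of times, and for
$N/d\to\alpha+\epsilon$ they have
$\limsup\tr(A\,\mse_N)\le\tr(AV^*_\alpha)$.
\end{proposition}
\begin{proof}
For an RCT, each $J_{t,a}$ has slope at least
$k=\min_a\kappa_a(0,\Sigma_{aa})/(2K)>0$ on $[0,\Sigma_{aa}]$. Choose
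$n$ with $L\alpha/n\le k\epsilon/2$, and cut $[0,\alpha]$ into $n$
equal pieces. Start with an RCT of length $\epsilon/2$ as a pilot, and
put another RCT of length $\epsilon/(2n)$ before each piece. Let
$\tilde V^*$ be the learning curve of the padded plan.

Let $t'$ be interior to the RCT just before piece $\ell$. The pilot
adds at least as much slope to $\bar J$ as piece $\ell$ would. By
Proposition~\ref{prop:plans}(a),
\begin{equation}\label{eq:ahead}
\tilde V^*_{t'}\preceq V^*_{\ell\alpha/n}\preceq V_t\quad\text{for almost all $t$ in piece $\ell$}.
\end{equation}
In particular the padded plan is feasible.

Suppose inductively that we have designs with the right limiting record
up to the start of piece $\ell$, which assign uniformly at random in
the RCT periods. Choose $t'$ to be a continuity point of $\tilde V^*$.
Put $\hat\Theta=\hat\Theta_{\lfloor t'd\rfloor}$ and
$Q=\Sigma-\tilde V^*_{t'}$. Theorem~\ref{thm:eff}(ii) and
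Proposition~\ref{prop:plans}(c) show that
$\hat\Theta^\tran\hat\Theta/d$ and $\hat\Theta^\tran\Theta/d$ converge
to $Q$. For the subjects in piece $\ell$, the pairs
$(\hat\Theta^\tran F_i,u_i)$ are IID given $(\Theta,\hat\Theta)$.
By~\eqref{eq:lind}, their law converges to that of $(w',u)$, where
$w'\sim\dnorm(0,Q)$ and $u-w'$ is an independent
$\dnorm(0,\tilde V^*_{t'})$ vector.

By~\eqref{eq:ahead}, we can generate the noise in~\eqref{eq:plan} in
two independent stages, from $w$ to such a $w'$ and then from $w'$ to
$u$. Let $\pi'_t$ be the resulting conditional law of $z$ given $w'$.
Drawing $z$ from $\pi'_t(\cdot\giv w')$ gives $(u,z)$ the law $\mu_t$.
If $\pi'$ is continuous in $(t,w')$, then applying it to
$\hat\Theta^\tran F_i$ produces the required record, by the law of
large numbers. In general, approximate $\pi'$ in $L^1$ by continuous
rules, and let the approximation improve slowly with $d$. This
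completes the induction. The bound on $\mse_N$ is~\eqref{eq:ahead} with
$\ell=n$, because later data can only reduce the error.
\end{proof}

Letting $\epsilon\to0$ slowly shows that the record of every feasible
plan, on any bounded interval, is a limit of records of designs. We can
now replace~\eqref{eq:value} by a problem that has no $d$ in it,
\begin{equation}\label{eq:control}
v(\alpha)=\sup_{\text{feasible plans}}\Bigl\{\int_0^\alpha\!\!\int g_z(u)\,\mu_t(\mathrm{d}u,\mathrm{d}z)\rd t-\tr(AV^*_\alpha)\Bigr\}.
\end{equation}

\begin{theorem}\label{thm:value}
The supremum in~\eqref{eq:control} is attained by a plan with
$V_t=V_t^*$ for almost all $t$. If $N/d\to\alpha>0$, then
$v_{N,d}\to v(\alpha)$, except for at most countably many $\alpha$.
When $A=0$ there are no exceptions.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:eff} to nearly optimal designs. Their gains are
uniformly integrable, so the limit superior of their values is at most
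the expected value of a random feasible plan. Hence
$\limsup v_{N,d}\le v(\alpha)$.

The gain per unit time of any plan is at most some $C$ in absolute
value. For $\alpha'<\alpha$, Proposition~\ref{prop:attain} with
$\epsilon=\alpha-\alpha'$ gives
$\liminf v_{N,d}\ge v(\alpha')-C(\alpha-\alpha')$. The two bounds show
that $v(\alpha)+C\alpha$ is nondecreasing, and that
$v_{N,d}\to v(\alpha)$ wherever $v$ is left continuous. When $A=0$, the
function $v$ is Lipschitz.

Finally, Proposition~\ref{prop:attain} supplies designs, with $N/d$
tending slowly to $\alpha$ from above, whose values have limit inferior
at least $v(\alpha)$. The random plan that Theorem~\ref{thm:eff}
extracts from them has expected value at least $v(\alpha)$. It is
therefore optimal with probability one.
\end{proof}

\section{Sliding scales}\label{sec:sliding}

A plan may use any sliding scale $\pi_t(a\giv w)$ of treatment
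probabilities. Here we show that an optimal one has a simple form. Let
$\bar g_{t,a}(w)=\e(g_a(w+V_t^{1/2}G))$ be the expected gain from
treatment $a$ for a subject with score $w$.

\begin{theorem}\label{thm:index}
Take any optimal plan for~\eqref{eq:control}. For almost every
$t\le\alpha$ there are a number $\zeta_0\ge0$ and finite nonnegative
measures $\zeta_a$ on $[0,V_{t,aa}]$, not all zero, such that with
probability one the treatment at time $t$ maximizes the index
\begin{equation}\label{eq:index}
\zeta_0\,\bar g_{t,a}(w)+\int\kappa_a(w_a,V_{t,aa},m)\,\zeta_a(\mathrm{d}m).
\end{equation}
\end{theorem}
\begin{proof}
The argument is that of the complete class theorem of \citet{wald}. Fix
$t$ and let $w\sim\dnorm(0,\Sigma-V_t)$. To a rule $\pi$ attach its
gain $\e(\sum_a\pi(a\giv w)\bar g_{t,a}(w))$ and the $K$ functions
$$
m\mapsto\e\bigl(\pi(a\giv w)\,\kappa_a(w_a,V_{t,aa},m)\bigr),\qquad m\in[0,V_{t,aa}].
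$$
They are continuous, and are twice the slopes of the corresponding
$J_{t,a}$. Say that $\pi$ beats $\pi_t$ if its gain is strictly larger
and each of its $K$ functions is strictly larger at every $m$.

Fix a countable family of continuous rules, dense among continuous
rules for locally uniform convergence. Because the $\kappa_a$ are
bounded, if any rule beats $\pi_t$ then one from this family does.
Suppose that $\pi_t$ is beaten for a set of $t\le\alpha$ of positive
measure. Then a single rule beats it on a set of positive measure. Use
that rule there, keeping $V_t$ as it was. By
Proposition~\ref{prop:plans}(a), no $V_t^*$ increases. The new plan is
feasible and has strictly larger value, a contradiction.

So for almost all $t$, the convex set of attainable differences from
$\pi_t$ misses the open positive cone in
$\real\times\prod_aC[0,V_{t,aa}]$. The Hahn--Banach and Riesz theorems
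give nonnegative $(\zeta_0,\zeta_1,\dots,\zeta_K)\ne0$ for which
$\pi_t$ maximizes the expected index. It must then maximize the index
for almost every $w$.
\end{proof}

An optimal plan can thus randomize only where two indices are exactly
tied. The theorem says nothing if they are tied everywhere. That can
happen in linear regression, which we solve directly next.

\section{Linear regression}\label{sec:linear}

Suppose that $Y_i=u_{i,z_i}+\varepsilon_i$, with IID errors. Then
$j_a(w,m)=j(m)$ does not depend on $w$. For Gaussian errors,
$j(m)=\frac12\log(1+m/\sigma^2)$. For $n\in[0,\infty)^K$, let
$\cv(n)=\sv(r)$, where $r$ is the largest minimizer of
\begin{equation}\label{eq:lin}
\si(r)+\sum_a\sup_{m\ge0}\{n_aj(m)-r_am/2\}.
\end{equation}
Let $n_a(t)=\int_0^t\mu_s(z=a)\rd s$ be the amount of treatment $a$
that a plan has used. We have
$J_{s,a}(m)=\mu_s(z=a)\,j(m\wedge V_{s,aa})$, and
Proposition~\ref{prop:plans}(c) lets us drop the truncation. Every
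feasible plan therefore has
\begin{equation}\label{eq:counts}
V_t^*=\cv(n(t)).
\end{equation}
It matters how many subjects got each treatment, and not which ones.

Now take $K=2$ and $Y_i=F_i^\tran\beta+z_iF_i^\tran\gamma+\varepsilon_i$.
Let $c=(1/2,-1/2)^\tran$, so that $\gamma=\Theta c$. Put
$m_\gamma(n)=c^\tran\cv(n)c$ and $q(n)=c^\tran\Sigma c-m_\gamma(n)$.
The gain is $\e(Y)$ less a cost $\tau$ for each treated subject. We
take $A=\lambda cc^\tran$, which charges $\lambda$ for the mean squared
error of $\hat\gamma$. Let $\varphi$ and $\Phi$ be the standard
Gaussian density and distribution function.

\begin{proposition}\label{prop:linear}
Let $0<p<1$. For every sequence of designs with
$\Pr(z_i=1\giv\ch_{i-1})=p$, we have $\mse_N\to\cv(pt,(1-p)t)$ when
$N/d\to t>0$, provided that this curve is continuous at $t$. Moreover,
\begin{equation}\label{eq:linvalue}
v(\alpha)=\max_n\Bigl\{\int_0^\alpha\Bigl(2\varphi(\Phi^{-1}(n_+'(t)))\sqrt{q(n(t))}-\tau n_+'(t)\Bigr)\rd t-\lambda m_\gamma(n(\alpha))\Bigr\},
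\end{equation}
over paths with $n_+(0)=0$, $0\le n_+'\le1$ and $n_-(t)=t-n_+(t)$. An
optimal plan is an RDD that treats the top fraction $n_+'(t)$ of
subjects, ranked by their estimated treatment effect.
\end{proposition}
\begin{proof}
Every limiting plan of such designs has $n(t)=(pt,(1-p)t)$, by the
martingale law of large numbers. The first claim follows
from~\eqref{eq:counts} and Theorem~\ref{thm:eff}(ii).

For a plan with $V_t=V_t^*$, the gain at time $t$ is
$\e(z\,c^\tran w)-\tau n_+'(t)$, where $c^\tran w\sim\dnorm(0,q(n(t)))$.
For a given treated fraction, this is largest when $z$ thresholds
$c^\tran w$, and it then equals the integrand in~\eqref{eq:linvalue}.
With Theorem~\ref{thm:value}, this bounds $v(\alpha)$ from above.
Conversely, given a path $n$, apply Theorem~\ref{thm:eff} to designs
that toss independent coins following it. This yields a plan with
$V_t=V^*_t=\cv(n(t))$. Replacing its rule by a threshold with the same
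treated fraction leaves every $J_{t,a}$ unchanged. The result is
feasible and has the stated value.
\end{proof}

Consider a tie-breaker that treats half of the subjects, using the rank
of $F_i^\tran\hat\gamma_{i-1}$ in its distribution given the past, with
ties ranked at random. Its limiting error is the same for all
$\Delta\in[0,1]$. By Theorem~\ref{thm:eff}(ii), its gain at time $t$
before costs is
$$
2\varphi\bigl(\Phi^{-1}((1+\Delta)/2)\bigr)\sqrt{q(t/2,t/2)},
$$
which decreases with $\Delta$. So $\Delta=0$ is best for every
$\lambda$. With a single Gaussian feature and unknown intercepts, the
RCT is $2.75$ times as efficient as the RDD \citep{goldberger}. For
refitting a score with many features, the ratio is $1$.

Exploration still has a role, through the position of the cutoff.
Suppose that $\tau>0$, and that $\gamma$ has mean zero and is
independent of the control coefficients $\theta_-$. The myopic rule
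then never treats anybody, and never learns anything about $\gamma$.
Equation~\eqref{eq:linvalue} says how many subjects to treat instead.

The model of \citet{singhvi} has one coefficient vector and $K$
independent candidate feature vectors per round. Up to scaling, it is
the case $b=K$ with $\vartheta$ a random multiple of the identity. Then
$\si$ and $\sv$ depend on $r$ only through its sum. For a given sum,
the second term of~\eqref{eq:lin} is minimized by taking $r$
proportional to $n$, so $\cv(n(t))$ depends only on $t$. All plans
learn equally, and the greedy plan is optimal. This extends their
conclusion to all of the priors, features and errors in
Section~\ref{sec:setup}.

\section{Binary outcomes}\label{sec:binary}

Now let $K=2$ and $\Pr(Y=1\giv u,z)=\Lambda(u_z+\delta_z)$, where
$\Lambda$ is the logistic or the Gaussian distribution function. Some
subjects are now more informative than others, because
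\begin{equation}\label{eq:fisher}
\kappa_z(w,m)=\frac{P'(w)^2}{P(w)(1-P(w))},\qquad P(w)=\e\bigl(\Lambda(w+\delta_z+\sqrt m\,G)\bigr).
\end{equation}
For the probit model this is
$(1+m)^{-1}k((w+\delta_z)/\sqrt{1+m})$, where
$k=\varphi^2/(\Phi(1-\Phi))$. \citet{sampford} proved that the even
function $k(x)$ is decreasing in $|x|$. Being analytic, it is strictly
decreasing.

We first show that the width of a tie-breaker window matters. Let the
two treatments share one coefficient vector $\theta$, with
$\Pr(Y=1\giv F,z)=\Phi(F^\tran\theta+\delta z)$. Run an RCT up to a
time $t_0>0$ at which its learning curve is continuous, and fit
$\hat\theta$. Assign later subjects by a tie-breaker on the rank of
$F^\tran\hat\theta$, with $z=1$ at the top, $z=-1$ at the bottom, and
the middle fraction $\Delta$ randomized.

\begin{proposition}\label{prop:probit}
For every $t>t_0$, the error variance $V^*_{t,zz}$ of this design is
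strictly decreasing in $\Delta$ if $\delta>0$, and strictly increasing
in $\Delta$ if $\delta<0$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:eff}(ii), the records converge to that of a
feasible plan with $V_s=V^*_{t_0}$ for $s>t_0$. Its score is a centered
Gaussian scalar $w$, with positive variance by~\eqref{eq:state}. Its
rule $p(w)=\pi_s(1\giv w)$ has $p(-w)=1-p(w)$. Fix $m$ and write
$\kappa_z(w,V_{s,zz},m)=\kappa^\circ(w+\delta z)$. The function
$\kappa^\circ$ is a Gaussian smoothing of a rescaled $k$, so it is even
and strictly decreasing in $|w|$. For either $z$, the slope of
$J_{s,z}$ at $m$ is
$$
\tfrac12\e\bigl(1\{w>0\}\{p(w)\kappa^\circ(w+\delta)+(1-p(w))\kappa^\circ(w-\delta)\}\bigr).
$$
Increasing $\Delta$ lowers $p(w)$ from $1$ to $1/2$ on an interval of
positive $w$. If $\delta>0$, this strictly increases every slope. Then
$r_t(0)$ cannot decrease, by Proposition~\ref{prop:plans}(a), and it
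cannot stay the same, by~\eqref{eq:state}. The error variance is a
strictly decreasing function of $r_++r_-$. The case $\delta<0$ is the
same with the inequalities reversed.
\end{proof}

When a helpful treatment goes to those already likely to succeed, as
with a merit award, the RDD pushes outcomes toward certainty and
randomizing improves the refitted score. When it goes to those likely
to fail, as with remedial help, the RDD is more informative than the
RCT.

Although a window can help, a coin is not the best way to use it. We
return to two separate coefficient vectors, and let the gain be the
probability of success less a cost, $g_z(u)=\Lambda(u_z+\delta_z)-\tau_z$.

\begin{proposition}\label{prop:nocoin}
In the logistic or probit model with $\Sigma$ nonsingular, take any
$A\succeq0$ and any optimal plan with $V_t=V_t^*$. For almost every
$t\le\alpha$, the treatment is almost surely a deterministic function
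of the score.
\end{proposition}
\begin{proof}
The claim is trivial while one treatment has not yet been used.
Afterwards $r=r_t(0)$ has positive entries, by~\eqref{eq:state}. If
$c^\tran(\Sigma-\sv(r))c=0$, then $\hat\vartheta c=0$. So $\vartheta c$
is orthogonal to every observation
$\sqrt{r_a}\,\vartheta e_a+G_a$, which gives $\Sigma c=0$ and hence
$c=0$. The score $w$ therefore has a density on $\real^2$.

The functions~\eqref{eq:fisher} tend to zero as $w\to\pm\infty$, and
extend analytically to a horizontal strip on which they are bounded
uniformly in $m$. For the probit model, this holds because
$\Phi(1-\Phi)$ has no real zeros, and $1-\Phi(x)\sim\varphi(x)/x$
uniformly in a strip as $\operatorname{Re}x\to\infty$. For the logistic
model, when $|\operatorname{Im}x|\le1$, the real part and the modulus
of $\Lambda(x)$ are within constant factors of
$\Lambda(\operatorname{Re}x)$, and likewise for $1-\Lambda$. Since
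$\Lambda'=\Lambda(1-\Lambda)$, the modulus of~\eqref{eq:fisher} is at
most a constant times $P(1-P)$ evaluated at $\operatorname{Re}w$.

It follows that the index~\eqref{eq:index} of treatment $z$ is a real
analytic function of $w_z$ alone. If $\zeta_0>0$, it has different
limits at $\pm\infty$. If $\zeta_0=0$ and $\zeta_z\ne0$, it is positive
and tends to zero. At least one index is thus nonconstant. The
difference of the two is a nonzero analytic function on $\real^2$, and
it vanishes with probability zero.
\end{proof}

Like a tie-breaker, the index rule can overrule the estimated gain when
two treatments are close. It decides those cases by which outcome would
be more informative.

\section{Discussion}\label{sec:discussion}

With many features, the tradeoff between gain and learning has an exact
solution. A proposed design can be evaluated from~\eqref{eq:main},
which involves $K$ unknowns and low dimensional integrals, and then
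compared with the optimum~\eqref{eq:control}. For outcomes with
additive noise, the planner needs to decide only how many subjects to
treat as time goes on. For binary outcomes it also pays to ask which
treatment would leave a subject's outcome more in doubt.

These findings concern the accuracy of the score as a whole, to first
order in $d$. They do not conflict with those of \citet{ov}. The
variance of one particular coefficient, such as the treatment intercept
or the slope along the running variable, is too small a part of the
total to show in our limit. A tie-breaker can still reduce it.
Randomization also protects against a wrong model, and our analysis
takes the model and the prior to be correct.

We have assumed independent features, although mixing them linearly
within blocks can be absorbed into the prior. We have not covered
designs that inspect the features of future subjects. Our designs use
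posterior means, and for sparse priors there may be no fast way to
compute them. The best tradeoff attainable in polynomial time remains
open.

\begin{thebibliography}{99}

\bibitem[Barbier et~al.(2019)]{bkmmz}
J.~Barbier, F.~Krzakala, N.~Macris, L.~Miolane, and L.~Zdeborov\'a.
Optimal errors and phase transitions in high-dimensional generalized
linear models. \emph{Proceedings of the National Academy of Sciences},
116:5451--5460, 2019.

\bibitem[Barbier et~al.(2020)]{bmdk}
J.~Barbier, N.~Macris, M.~Dia, and F.~Krzakala. Mutual information and
optimality of approximate message-passing in random linear estimation.
\emph{IEEE Transactions on Information Theory}, 66:4270--4303, 2020.

\bibitem[Bastani et~al.(2021)]{bastani}
H.~Bastani, M.~Bayati, and K.~Khosravi. Mostly exploration-free
algorithms for contextual bandits. \emph{Management Science},
67:1329--1349, 2021.

\bibitem[Chen and Xia(2021)]{chenxia}
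H.-B. Chen and J.~Xia. Free energy of multi-layer generalized linear
models. arXiv:2108.12615, 2021.

\bibitem[Cui and Lu(2026)]{cuilu}
H.~Cui and Y.~M. Lu. Asymptotic theory of iterated empirical risk
minimization, with applications to active learning. arXiv:2601.23031,
2026.

\bibitem[Cui et~al.(2020)]{csz}
H.~Cui, L.~Saglietti, and L.~Zdeborov\'a. Large deviations for the
perceptron model and consequences for active learning. In
\emph{Mathematical and Scientific Machine Learning}, 2020.

\bibitem[Diaconis and Freedman(1984)]{df}
P.~Diaconis and D.~Freedman. Asymptotics of graphical projection
pursuit. \emph{Annals of Statistics}, 12:793--815, 1984.

\bibitem[Duncan(1970)]{duncan}
T.~E. Duncan. On the calculation of mutual information. \emph{SIAM
Journal on Applied Mathematics}, 19:215--220, 1970.

\bibitem[El~Alaoui and Montanari(2022)]{elalaoui}
A.~El~Alaoui and A.~Montanari. An information-theoretic view of
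stochastic localization. \emph{IEEE Transactions on Information
Theory}, 68:7423--7426, 2022.

\bibitem[Goldberger(1972)]{goldberger}
A.~S. Goldberger. Selection bias in evaluating treatment effects: Some
formal illustrations. Discussion paper, Institute for Research on
Poverty, University of Wisconsin--Madison, 1972.

\bibitem[Goldenshluger and Zeevi(2013)]{gz}
A.~Goldenshluger and A.~Zeevi. A linear response bandit problem.
\emph{Stochastic Systems}, 3:230--261, 2013.

\bibitem[Guo et~al.(2005)]{gsv}
D.~Guo, S.~Shamai, and S.~Verd\'u. Mutual information and minimum
mean-square error in Gaussian channels. \emph{IEEE Transactions on
Information Theory}, 51:1261--1282, 2005.

\bibitem[Kluger and Owen(2023)]{kluger}
D.~M. Kluger and A.~B. Owen. Kernel regression analysis of tie-breaker
designs. \emph{Electronic Journal of Statistics}, 17, 2023.
arXiv:2101.09605.

\bibitem[Kolossov et~al.(2024)]{kolossov}
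G.~Kolossov, A.~Montanari, and P.~Tandon. Towards a statistical theory
of data selection under weak supervision. In \emph{International
Conference on Learning Representations}, 2024.

\bibitem[Li and Owen(2023)]{li}
H.~H. Li and A.~B. Owen. A general characterization of optimal
tie-breaker designs. \emph{Annals of Statistics}, 51, 2023.
arXiv:2202.12511.

\bibitem[Montanari(2008)]{montanari}
A.~Montanari. Estimating random variables from random sparse
observations. \emph{European Transactions on Telecommunications},
19:385--403, 2008.

\bibitem[Morrison and Owen(2024)]{morrison}
T.~P. Morrison and A.~B. Owen. Multivariate tie-breaker designs.
\emph{Electronic Journal of Statistics}, 18, 2024. arXiv:2202.10030.

\bibitem[Mourrat(2021)]{mourrat}
J.-C. Mourrat. Hamilton--Jacobi equations for mean-field disordered
systems. \emph{Annales Henri Lebesgue}, 4:453--484, 2021.

\bibitem[Owen and Varian(2020)]{ov}
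A.~B. Owen and H.~Varian. Optimizing the tie-breaker regression
discontinuity design. \emph{Electronic Journal of Statistics}, 14,
2020. arXiv:1808.07563.

\bibitem[Reeves and Pfister(2019)]{reeves}
G.~Reeves and H.~D. Pfister. The replica-symmetric prediction for
random linear estimation with Gaussian matrices is exact. \emph{IEEE
Transactions on Information Theory}, 65:2252--2283, 2019.

\bibitem[Sampford(1953)]{sampford}
M.~R. Sampford. Some inequalities on Mill's ratio and related
functions. \emph{Annals of Mathematical Statistics}, 24:130--132, 1953.

\bibitem[Seung et~al.(1992)]{sos}
H.~S. Seung, M.~Opper, and H.~Sompolinsky. Query by committee. In
\emph{Proceedings of the Fifth Annual Workshop on Computational
Learning Theory}, pages 287--294, 1992.

\bibitem[Singhvi et~al.(2026)]{singhvi}
P.~Singhvi, Y.~Zou, and A.~Bhattacharjee. Exact Bayes regret and
asymptotic optimality in high-dimensional Gaussian bandits.
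arXiv:2609.28718, 2026.

\bibitem[Topkis(1978)]{topkis}
D.~M. Topkis. Minimizing a submodular function on a lattice.
\emph{Operations Research}, 26:305--321, 1978.

\bibitem[Wald(1950)]{wald}
A.~Wald. \emph{Statistical Decision Functions}. Wiley, New York, 1950.

\bibitem[Woodroofe(1979)]{woodroofe}
M.~Woodroofe. A one-armed bandit problem with a concomitant variable.
\emph{Journal of the American Statistical Association}, 74:799--806,
1979.

\end{thebibliography}

\end{document}
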